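\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainm}{Main Theorem}
\newtheorem*{theorem*}{Theorem}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\pp}{\operatorname{pp}}
\newcommand{\eq}{\mathrm{eq}}

\title{Vaught's conjecture for modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Vaught's conjecture for modules over an arbitrary countable ring.

\begin{theorem*}
Assume $R$ is a countable ring with unity. Every first-order theory of $R$-modules has either at most $\aleph_0$ or exactly $2^{\aleph_0}$ countable models up to isomorphism.
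\end{theorem*}

The theorem remains true when the axioms may involve countable positive primitive formulas. It therefore covers classes that are not first-order axiomatizable, such as the absolutely pure modules.
\end{abstract}

\maketitle

\section{Introduction}

For a class of structures $K$, let $I(K,\lambda)$ be the number of members of $K$ of cardinality $\lambda$ up to isomorphism. Mazari-Armida \cite{maz} determined when $I(K,\lambda)=1$ for all $\lambda>\operatorname{card}(R)+\aleph_0$, where $K$ is the class of flat, absolutely pure or locally pure-injective $R$-modules. The invariants he used are multiplicities of indecomposable modules with local endomorphism rings. Trlifaj \cite{trl} and \v{S}aroch and Trlifaj \cite{satr} then transferred categoricity in all deconstructible classes. For abstract elementary classes in general, two recent preprints establish eventual categoricity \cite{oai2} and show that the threshold conjectured by Shelah fails under CH \cite{oai1}.

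These results count uncountable models. For first-order theories of modules the uncountable count has been understood since the 1980s \cite{zie}, \cite[Chapter 7]{pre88}. The countable count is the subject of \emph{Vaught's conjecture} \cite{vau}: a countable theory has at most $\aleph_0$ or exactly $2^{\aleph_0}$ countable models.

For modules the conjecture has been verified under restrictions on the theory or on the ring. Garavaglia \cite{gar} proved it for totally transcendental modules. Buechler proved it for weakly minimal modules \cite{bue88} and for all superstable theories of finite rank \cite{bue08}. Ziegler \cite{zie} proved it over Dedekind domains, and Puninskaya over Dedekind prime rings and serial rings \cite{pun99,pun00}. It also holds for varieties \cite{bamc,hsv}. To our knowledge the general case, discussed in \cite[\S7.2]{pre88}, has remained open. We settle it.

A \emph{countable pp-formula} is a formula in finitely many free variables built from linear equations by countable conjunctions and existential quantifiers. Throughout, countable includes finite.

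\begin{mainm}
Assume $R$ is a countable ring with unity. Let $T$ be a countable set of sentences, each built from countable pp-formulas by the first-order connectives and quantifiers. Then either $T$ has at most $\aleph_0$ countable models up to isomorphism, or it has a perfect set of pairwise non-isomorphic countable models. In particular, Vaught's conjecture holds for every first-order theory of $R$-modules.
\end{mainm}

The proof is in ZFC, and the perfect set makes the statement meaningful under CH as well.

As in \cite{maz}, models are told apart by multiplicities of indecomposable objects. Ours are the simple objects in a category of pairs of \emph{infinitary} pp-formulas. The proof has three steps.
\begin{enumerate}
\item Given infinitely many simple pairs whose dimensions are not fixed by $T$, we can vary these dimensions independently and obtain $2^{\aleph_0}$ models.
\item In a counterexample, no countable set of pp-formulas determines the orbits of the endomorphism rings of the models.
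\item We carry this failure over to pp-formulas of uncountable size. Such a formula implies each of its small approximations, and this yields a simple pair that is not isomorphic to any smaller pair. Repeating the argument $\omega$ times supplies the pairs needed in (1).
\end{enumerate}

Several ingredients are borrowed. Minimal pairs and their indecomposable hulls are due to Ziegler \cite{zie}. Infinitary pp-formulas were studied by Shelah \cite{sh977}, and approximations of formulas by Kueker \cite{kue}. The idea of following a hypothetical counterexample to uncountable levels goes back to Harnik and Makkai \cite{hama} and to Harrington; see \cite{bfkl}. Step (3) is related to the use of elementary embeddings by Eklof and Shelah \cite{eksh} to produce homomorphisms of abelian groups.

Section 2 introduces the structures that we use in place of modules. Section 3 proves the Main Theorem. Section 4 lists some open problems.

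\section{Basic results and preliminaries}

We fix a countable ring $R$ with unity. Modules are left modules, and $L_R$ is their language.

\subsection{Abelian structures}
An \emph{abelian structure} is a possibly many-sorted structure whose sorts are abelian groups, whose functions are additive and whose relations are subgroups. Its pp-formulas define subgroups. We write $\psi\le\varphi$ in $N$ if $\psi(N)\subseteq\varphi(N)$, and then call $\varphi/\psi$ a \emph{pair}.

\begin{fact}[Baur, Monk, Fisher; see \cite{fis,zie,pre88}]\label{bm}
In an abelian structure every formula is equivalent to a Boolean combination of pp-formulas. Two abelian structures in the same language are elementarily equivalent if each index $[\varphi:\varphi\wedge\psi]$, for $\varphi,\psi$ pp-formulas, is the same finite number in both or is infinite in both.
\end{fact}

\begin{fact}[Neumann \cite{neu}]\label{neu}
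A group is not a union of finitely many cosets of subgroups of infinite index.
\end{fact}

We will use the following consequence.
\begin{itemize}
\item[$(\dagger)$] Let $Y$ be a non-empty set obtained from a coset of $K$ by removing cosets of $K_1,\dots,K_m$. Let $K'$ be the intersection of $K$ with those $K_j$ for which $[K:K\cap K_j]$ is finite. Then $K'\subseteq Y-Y$.
\end{itemize}
Indeed, let $y\in Y$ and $z\in K'$. The part of $y+K'$ outside $Y\cap(Y+z)$ is a finite union of cosets of subgroups of infinite index in $K'$. So $Y\cap (Y+z)\neq\emptyset$.

The pairs of $N$, with the pp-definable homomorphisms between them, form an abelian category $\A(N)$ \cite[\S3.2.2]{pre09}. It depends only on which inclusions $\psi\le\varphi$ hold in $N$. The subobjects of $\varphi/\psi$ are the pairs $\chi/\psi$ with $\psi\le\chi\le\varphi$. Evaluation $A\mapsto A(N)$ is a faithful exact functor. The words \emph{simple}, \emph{length} and \emph{isomorphic}, applied to pairs, refer to $\A(N)$. Adding a sort for each pair, together with its quotient map, gives an abelian structure $N^{\eq}$.

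\begin{fact}[\cite{gab}; see \cite{her,pre09}]\label{lex}
Let $\A$ be a small abelian category. The left exact functors $\A\to\mathrm{Ab}$ form a Grothendieck category, generated by the functors $h_A=\Hom(A,-)$. The contravariant functor $A\mapsto h_A$ is exact and fully faithful, and $\Hom(h_A,F)=F(A)$. The finitely generated subobjects of $h_A$ are the $h_{A/B}$ with $B\le A$. Every injective object is an exact functor.
\end{fact}

\begin{fact}[\cite{eva}]\label{canc}
In a Grothendieck category, a finite direct sum of objects with local endomorphism rings cancels from direct sums. In particular, a finite direct sum of indecomposable injectives does.
\end{fact}

This is usually stated for modules. To pass to a Grothendieck category, apply $\Hom(E,-)$, where $E$ is the ambient direct sum.

\subsection{Infinitary pp-formulas}
We name infinite conjunctions by relation symbols. For a set $\Delta$ of relation symbols, let $L(\Delta)$ denote the first-order language $L_R\cup\Delta$ and also its set of formulas. A \emph{$\Delta$-formula} is a pp-formula of $L(\Delta)$.

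\begin{defin}
A \emph{fragment} is a set $\Delta$ of relation symbols together with, for each $k$-ary $P\in\Delta$, a set $\Phi_P$ of $\Delta$-formulas in $x_1,\dots,x_k$. We require that the relation ``$Q$ occurs in a member of $\Phi_P$'' be well-founded.

For $X\subseteq\Delta$, we write $\Delta\rest X$ for the fragment with symbols $X$ and sets $\Phi_P\cap L(X)$. We call $X$ a \emph{subfragment} if $\Phi_P\subseteq L(X)$ for all $P\in X$.
\end{defin}

Every module $M$ has a unique expansion to $L(\Delta)$ with $P(M)=\bigcap_{\varphi\in\Phi_P}\varphi(M)$ for all $P$. We call it the \emph{standard} expansion and denote it by $M$ too. Homomorphisms of modules preserve $\Delta$-formulas.

Fix $T$ as in the Main Theorem. We regard it as a first-order theory in $L(\Delta_T)$ for a countable fragment $\Delta_T$. From now on every fragment has $\Delta_T$ as a subfragment, and every set $X$ to which we restrict contains $\Delta_T$. A \emph{model of $T$} is a module whose standard expansion satisfies $T$. The models of $T$ are the models of a sentence of $L_{\omega_1,\omega}$.

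We say that $T$ is \emph{scattered} if, for each countable set $F$ of $L_{\omega_1,\omega}$-formulas, only countably many $F$-types are realized by finite tuples in countable models of $T$. The empty tuple is included.

\begin{fact}[Morley \cite{mor}; see \cite{mar}]\label{morley}
If $T$ is not scattered, it has a perfect set of pairwise non-isomorphic countable models.
\end{fact}

\subsection{Weak models}

\begin{defin}
A \emph{weak model} for a fragment $\Delta$ is an abelian $L(\Delta)$-structure $N$ that expands a module, satisfies $T$, and has the following property. For each $P\in\Delta$, the subgroup $P(N)$ is the largest one defined by a $\Delta$-formula and contained in $\varphi(N)$ for all $\varphi\in\Phi_P$.

Let $c$ be a family of elements of $N^{\eq}$. We call $(N,c)$ \emph{adequate} if, for each $P\in\Delta$, every $c$-definable set contained in $\varphi(N)$ for all $\varphi\in\Phi_P$ is contained in $P(N)$. An \emph{adequate type over $\Delta$} is the complete theory of an adequate $(N,c)$, where $c$ is a finite, possibly empty, tuple from $N$.
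\end{defin}

Both properties depend only on the complete theory. The standard expansion of a model of $T$ is adequate with any parameters. If $N$ is a weak model for $\Delta$, then $N\rest L(X)$ is a weak model for $\Delta\rest X$ for a club of countable $X$. To see this, close $X$ under choosing, for each $\chi\not\le P$, some $\varphi\in\Phi_P$ with $\chi\not\le\varphi$.

\begin{lemma}\label{omit}
Assume $\Delta$ and $c$ are countable and $(N,c)$ is adequate. Then there is a countable model $M$ of $T$, and a family $c'$ in $M^{\eq}$, with $(M,c')\equiv(N,c)$. Moreover, $(M,c')$ can be chosen to omit any countably many given partial types that are not isolated in the theory of $(N,c)$.
\end{lemma}
\begin{proof}
Adequacy says that no type $\Phi_P\cup\{\neg P\}$ is isolated. Omit these types along with the given ones. By well-founded induction, the resulting structure is the standard expansion of its underlying module.
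\end{proof}

For $k$-ary $P$ we write $N^k/P$ for the pair $(\bar x=\bar x)/P$.

\begin{lemma}\label{crit}
Let $N$ be a weak model for $\Delta$.
\begin{enumerate}
\item If $B$ is a $\Delta$-formula and $(B+P)/P$ has finite length, then $B\wedge\varphi_0\le P$ for some finite conjunction $\varphi_0$ of members of $\Phi_P$.
\item Let $c$ be a finite tuple in $N^{\eq}$ such that $(N,c)$ is not adequate. Then there are $P\in\Delta$, a subobject $D$ of the sort of $c$ with $c\in D(N)$, and a morphism $f:D\to N^k/P$, such that $f(c)\ne0$ and $f(c)\in\varphi/P$ for all $\varphi\in\Phi_P$.
\item If each member of a family $c$ lies in a sort of finite length, then $(N,c)$ is adequate. In particular, $N$ with no parameters is adequate.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The formulas $(B+P)\wedge\varphi_0$ form a downward directed family in an interval of finite length. The least member lies below every $\varphi\in\Phi_P$, so it lies below $P$.

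(2) There are $P$ and a non-empty $c$-definable set $Y$ that is disjoint from $P(N)$ and contained in $\varphi(N)$ for all $\varphi\in\Phi_P$. By Fact \ref{bm} we may assume $Y=\rho(N,c)\setminus\bigcup_{j\le m}\rho_j(N,c)$, with $\rho$ and the $\rho_j$ pp-formulas. Let $K=\rho(N,0)$. By $(\dagger)$, some pp-definable subgroup $K'$ of finite index in $K$ is contained in $Y-Y$. So $K'\le\varphi$ for all $\varphi\in\Phi_P$, and hence $K'\le P$.

Thus $(K+P)/P$ is finite, and (1) gives $\varphi_0$ with $K\wedge\varphi_0\le P$. The formula $\rho(y,x)\wedge\varphi_0(y)$ then defines a partial homomorphism $f:x\mapsto y+P$. We have $f(c)=y+P$ for every $y\in Y$, so $f$ is as required.

(3) Adequacy involves finitely many parameters at a time. The image of a morphism $f$ as in (2) would have finite length, so (1) would give $f(c)=0$.
\end{proof}

\section{Main results}

By Fact \ref{morley} we may work under the following assumption. Our goal is to show that $T$ has only countably many countable models.

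\begin{hypothesis}\label{hyp}
$T$ is scattered.
\end{hypothesis}

In particular, for each countable fragment $\Delta$, only countably many $L(\Delta)$-types are realized in the structures $M^{\eq}$, for $M$ a countable model of $T$.

\subsection{Simple pairs}

\begin{lemma}\label{simple}
In a weak model for any fragment, every non-zero pair has a simple subquotient.
\end{lemma}
\begin{proof}
Suppose that $S\ne0$ has no simple subquotient in $N$. The subobjects of $S$ remain densely ordered when we restrict to $L(X)$, for a club of countable $X$. So we may assume that the fragment is countable. Whenever $\chi'<\chi$ are subobjects of $S$, the index $[\chi:\chi']$ is infinite.

We claim that no complete type of a non-zero element of $S$ is isolated. Otherwise, by Fact \ref{bm}, one is isolated by $\chi\wedge\bigwedge_{i\le m}\neg\chi_i$, where $\chi_i<\chi\le S$ and $\chi_0=0$. Let $\chi_j$ be maximal among the $\chi_i$, and choose $\chi'$ with $\chi_j<\chi'<\chi$. Then $\chi'$ lies below no $\chi_i$. By Fact \ref{neu}, both $\chi'\setminus\bigcup_i\chi_i$ and $\chi\setminus(\chi'\cup\bigcup_i\chi_i)$ are non-empty. This contradicts isolation.

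Only countably many types of non-zero elements of $S$ are realized in countable models of $T$. By Lemmas \ref{crit}(3) and \ref{omit}, some countable model $M\equiv N$ of $T$ omits all of them. This is absurd, since $S(M)\neq0$.
\end{proof}

A \emph{$\Delta_T$-pair} is a pair of $\Delta_T$-formulas. Its length is still computed in $\A(N)$, using all formulas of the fragment at hand.

\begin{lemma}\label{dim}
Let $N$ be a weak model for a countable fragment $\Delta$. There is no sequence $(G_j)_{j<\omega}$ of pairwise non-isomorphic simple pairs of $N$ such that no $G_j$ is a composition factor of a $\Delta_T$-pair of finite length.
\end{lemma}
\begin{proof}
Suppose that there is such a sequence. Put $\A=\A(N)$. For $G\in\A$ simple, $h_G$ is a simple object of the category in Fact \ref{lex}. Let $E_G$ be its injective hull. This is an exact functor on $\A$. The space $E_G(G)$ has dimension $1$ over the countable division ring $\End(G)$, and $E_G(G')=0$ for every simple $G'\not\cong G$.

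For $s\in\{1,2\}^\omega$ let
\[
F_s=\bigoplus_G E_G^{(d(G))},
\]
where $G$ runs over the simple objects up to isomorphism. Here $d(G_j)=s(j)$, and $d(G)$ is the dimension of $G(N)$ over $\End(G)$ for all other $G$. The functor $F_s$ is exact. It is faithful by Lemma \ref{simple}, since every $d(G)$ is non-zero.

Apply $F_s$ to the home sort, to the scalar multiplications and to the symbols of $\Delta$. This gives an abelian $L(\Delta)$-structure $N_s$. By exactness, $A(N_s)=F_s(A)$ for every pair $A$. By faithfulness, the same inclusions between $\Delta$-formulas hold in $N_s$ as in $N$.

Let $B$ be a $\Delta_T$-pair. If $B$ has infinite length, then $B(N)$ and $B(N_s)$ are both infinite. If it has finite length, then each composition factor has the same dimension in $N$ and in $N_s$, so $B(N)$ and $B(N_s)$ have the same size. By Fact \ref{bm}, $N_s$ and $N$ are elementarily equivalent in $L(\Delta_T)$. Hence $N_s$ is a weak model.

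Let $c_j$ be a basis of $G_j(N_s)$ over $\End(G_j)$, and let $c=(c_j)_{j<\omega}$. By Lemma \ref{crit}(3), $(N_s,c)$ is adequate. The partial type ``$x\in G_j$ and $x$ is not a linear combination of $c_j$'' is omitted in $(N_s,c)$, so it is not isolated. The independence of $c_j$ is part of the theory of $(N_s,c)$. Lemma \ref{omit} now gives a countable model $M_s$ of $T$ in which $G_j$ has dimension $s(j)$ for all $j$.

``$G_j$ has dimension $1$'' is expressed by a sentence of $L_{\omega_1,\omega}$ that does not depend on $s$. So the $M_s$ realize $2^{\aleph_0}$ types in a countable set of sentences, contradicting Hypothesis \ref{hyp}.
\end{proof}

\subsection{Closed models}
Let $\pp_\Delta(a)$ be the set of $\Delta$-formulas true of a tuple $a$.

\begin{defin}
A countable model $M$ of $T$ is \emph{$\Delta$-closed} if, whenever $a,b$ are finite tuples with $\pp_\Delta(a)\subseteq\pp_\Delta(b)$, some endomorphism of $M$ maps $a$ to $b$.
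\end{defin}

If $M$ is closed for a subfragment of $\Delta$, then it is $\Delta$-closed. We show that closed models are rare. To pass from endomorphisms to automorphisms we need a finiteness property.

\begin{lemma}\label{goldie}
Let $N$ be a weak model for a countable fragment, and let $B\in\A(N)$. Then $h_B$ has finite uniform dimension.
\end{lemma}
\begin{proof}
Otherwise $h_B$ has an infinite independent family of non-zero finitely generated subobjects. By Fact \ref{lex}, there are then proper subobjects $K_n<B$, for $n<\omega$, such that $B\to\prod_{n\in F}B/K_n$ is onto for every finite $F$. Put $K_F=\bigcap_{n\in F}K_n$.

Call a subobject $H\le B$ \emph{big} if $[K_F:H\cap K_F]$ is finite for some finite $F$. The big subobjects form a filter that contains every $K_n$. Let $\Y$ be the compact space of complete types of sort $B$, in the theory of $N$, all of whose subobject formulas are big. By Fact \ref{bm}, its topology has a basis given by the sets $Y=H\setminus\bigcup_{j\le m}H_j$, with $H$ and the $H_j$ big. Call such sets $Y$ \emph{basic}.

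A non-empty basic set is a union of cosets of a big subobject. By Fact \ref{neu}, such a coset is not covered by finitely many subobjects that are not big. So every non-empty basic set belongs to a type in $\Y$.

\emph{The space $\Y$ has no isolated points.} Let $Y$ be basic and contain a coset of the big subobject $H'$, where $[K_F:H'\cap K_F]$ is finite. For every finite $F'$ disjoint from $F$, the group $K_F$ maps onto $\prod_{n\in F'}B/K_n$. It follows that $H'$ maps onto $B/K_n$ for all but finitely many $n$. For such $n$, the basic sets $Y\cap K_n$ and $Y\setminus K_n$ are both non-empty.

Now let $P$ be a symbol, $D\le B$, and $f:D\to N^k/P$ a morphism. Let $Z_{P,f}$ be the closed set of types in $\Y$ that contain $x\in D$, $f(x)\ne0$, and $f(x)\in\varphi/P$ for all $\varphi\in\Phi_P$.

\emph{The set $Z_{P,f}$ is nowhere dense.} Suppose that it contains all types of $\Y$ in a non-empty basic set $Y=H\setminus\bigcup_jH_j$. Then $D$ and each $D_\varphi=f^{-1}(\varphi/P)$ are big. The basic sets $Y\setminus D$ and $Y\setminus D_\varphi$ belong to no type in $\Y$, so they are empty. By $(\dagger)$, some subobject $K'$ of finite index in $H$ is contained in $D$ and in all $D_\varphi$. Since $N$ is a weak model, $f(K')=0$. So $f(H\cap D)$ is finite, and Lemma \ref{crit}(1) shows that $f$ vanishes on $Y$. This is a contradiction.

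By the Baire category theorem, $2^{\aleph_0}$ types in $\Y$ lie outside all the sets $Z_{P,f}$. By Lemma \ref{crit}(2), applied in an elementary extension of $N$, and Lemma \ref{omit}, each of them is realized in a countable model of $T$. This contradicts Hypothesis \ref{hyp}.
\end{proof}

\begin{lemma}\label{closed}
For each countable fragment $\Delta$, there are only countably many $\Delta$-closed models up to isomorphism.
\end{lemma}
\begin{proof}
Form $\Delta_1$ by adding to $\Delta$ a symbol for the conjunction of each set $\pp_\Delta(a)$, where $a$ is a tuple in a countable model of $T$. This fragment is countable by Hypothesis \ref{hyp}.

Let $M$ be $\Delta$-closed, and work with its standard expansion to $L(\Delta_1)$. The symbol $\chi_a$ attached to a tuple $a$ defines $\End(M)a$. So $a$ lies in no proper subobject of $\chi_a$. View $M$ as an exact functor on $\A(M)$. By Fact \ref{lex}, an element of $A(M)$ lies in no proper subobject of $A$ exactly when the corresponding morphism $h_A\to M$ is a monomorphism.

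We show that $M$ is $\omega$-homogeneous. Let $a,b$ have the same type, and let $c\in M$. Put $\chi=\chi_a$ and $\chi'=\chi_{ac}$. The projection $\chi'\to\chi$ is onto, so $h_\chi\subseteq h_{\chi'}$. We have monomorphisms $a,b:h_\chi\to M$ and a monomorphism $ac:h_{\chi'}\to M$ extending $a$. We need a monomorphism $h_{\chi'}\to M$ extending $b$.

Let $E$ be the injective hull of the functor $M$. By Lemma \ref{goldie}, the injective hull of $h_\chi$ is a finite direct sum of indecomposables. By Fact \ref{canc}, there is an automorphism $\sigma$ of $E$ with $\sigma\circ a=b$. So $g=\sigma\circ(ac):h_{\chi'}\to E$ is a monomorphism extending $b$.

The subobject $g^{-1}(M)$ is essential in $h_{\chi'}$ and contains $h_\chi$. By Lemma \ref{goldie}, it contains a finitely generated essential subobject $U\supseteq h_\chi$. Then $U=h_C$ for a quotient $C$ of $\chi'$. Since the functor $M$ is exact, $g\rest U$ extends to a morphism $h_{\chi'}\to M$. This is a monomorphism because $U$ is essential. It gives $d\in M$ with $\pp_{\Delta_1}(bd)=\pp_{\Delta_1}(ac)$. By Fact \ref{bm}, $bd$ and $ac$ have the same type.

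A countable $\omega$-homogeneous structure is determined by the types it realizes. There are countably many relevant $L(\Delta_1)$-types, and the realization of each is expressed by a sentence of $L_{\omega_1,\omega}$. By Hypothesis \ref{hyp}, only countably many sets of realized types occur.
\end{proof}

\subsection{Approximations and limits}
We now use one large fragment. Recursively introduce a symbol $\bigwedge\Phi$ for every set $\Phi$ of pp-formulas, in given variables $x_1,\dots,x_k$, that use only symbols already introduced. Put $\Phi_{\bigwedge\Phi}=\Phi$. The \emph{size} of a symbol, formula or pair is the least infinite cardinal $\kappa$ such that its symbols, the symbols in their conjuncts, and so on, number at most $\kappa$.

Let $\Omega$ be the fragment of all symbols of size less than $\beth_\omega$. For infinite $\kappa<\beth_\omega$, let $\Omega_\kappa$ be the subfragment of symbols of size at most $\kappa$. It has at most $2^\kappa$ members. We may assume $\Delta_T\subseteq\Omega_{\aleph_0}$.

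For $X\subseteq\Omega$ with $|X|\le\kappa$, define the \emph{approximation} of $P\in\Omega$ recursively by
\[
P^X=\bigwedge\{\varphi^X:\varphi\in\Phi_P\cap L(X)\}.
\]
Here $\varphi^X$, for any first-order formula $\varphi$, is obtained by replacing each symbol $Q$ by $Q^X$. Then $P^X\in\Omega_\kappa$. If $X$ contains a subfragment containing $P$, then $P^X=P$. For a subfragment $\Delta$, the set $\Delta^X=\{P^X:P\in\Delta\cap X\}$ is again a subfragment.

For a weak model $N$ for $\Omega$, let $N^X$ be the $L(X)$-structure that interprets $P$ as $P^X(N)$. It is a weak model for $\Omega\rest X$. We also have
\begin{equation}\label{mono}
\varphi\le\varphi^X\quad\text{in $N$, for every $\Omega$-formula $\varphi$.}
\end{equation}
This follows by induction: $P\le\varphi\le\varphi^X$ for each $\varphi\in\Phi_P\cap L(X)$, and so $P\le P^X$.

Clubs and stationary sets below are taken in $[\Omega]^{\le\kappa}$. The club filter there is $\kappa^+$-complete and normal \cite[Chapter 8]{jec}.

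\begin{lemma}\label{limit}
Let $\Delta$ be a subfragment of $\Omega$, and let $S\subseteq[\Omega]^{\le\kappa}$ be stationary. For each $X\in S$, let $p_X$ be an adequate type over $\Delta\rest(\Delta\cap X)$. Then there are a stationary $S'\subseteq S$ and an adequate type $p$ over $\Delta$ such that $p_X$ is the restriction of $p$ to $L(\Delta\cap X)$ for every $X\in S'$.
\end{lemma}
\begin{proof}
We may assume that all $p_X$ use the same tuple of constants $c$. A stationary subset of $S$ \emph{forces} a sentence $\sigma$ if $\sigma\in p_X$ for all its members $X$. Every stationary $S_0\subseteq S$ has the following properties.
\begin{enumerate}
\item[(a)] For each $\sigma$, some stationary subset of $S_0$ forces $\sigma$ or forces $\neg\sigma$.
\item[(b)] For each $P\in\Delta$ and each formula $\theta(x,c)$, some stationary subset of $S_0$ forces $\forall x(\theta\to P)$, or forces $\exists x(\theta\wedge\neg\varphi)$ for a fixed $\varphi\in\Phi_P$.
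\end{enumerate}
Property (b) follows from the adequacy of the $p_X$ by pressing down.

Suppose that every stationary subset of $S$ has two stationary subsets forcing contradictory sentences. By bookkeeping, construct a countable $X_0$ with $\Delta_T\subseteq X_0\subseteq\Delta$, and a decreasing tree $(S_\eta)_{\eta\in2^{<\omega}}$ of stationary sets, as follows. The two successors of each node force contradictory sentences of $L(X_0)$. Each instance of (a) or (b) for $L(X_0)$ is met by all nodes of some level, and the witnesses $\varphi$ in (b) lie in $L(X_0)$. This is possible because each level adds only finitely many symbols to $X_0$.

The sentences of $L(X_0)$ with constants $c$ that are forced along a branch form a complete consistent theory. By (b), it is an adequate type over $\Delta\rest X_0$. By Lemma \ref{omit}, these $2^{\aleph_0}$ types are realized in countable models of $T$. This contradicts Hypothesis \ref{hyp}.

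So there is a stationary $S_0\subseteq S$ on which every sentence has a constant truth value modulo a non-stationary set. Let $p$ be the set of sentences whose value is true. Intersecting $S_0$ with a diagonal intersection of clubs gives $S'$. Each instance of adequacy for $p$ is inherited from $p_X$, for any $X\in S'$ containing the symbols involved.
\end{proof}

Let $N_X$ be a weak model for $\Omega$, for each $X\in[\Omega]^{\le\kappa}$. Apply Lemma \ref{limit} with $\Delta=\Omega$ to the theories of the structures $(N_X)^X$, which are adequate by Lemma \ref{crit}(3). We obtain a stationary set $S$ and a weak model $N^+$ for $\Omega$ such that
\begin{equation}\label{los}
N^+\models\sigma\iff N_X\models\sigma^X\qquad\text{for all $X\in S$ and all sentences $\sigma\in L(X)$.}
\end{equation}
We call $N^+$ a \emph{limit} of the $N_X$ along $S$.

The next notion expresses the failure of closedness in a form that passes to limits. For a set $\Phi$ of formulas, put $\exists y\,\Phi=\{\exists y\,\varphi:\varphi\in\Phi\}$.

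\begin{defin}
Let $N$ be a weak model for $\Omega$, and let $\Delta$ be a subfragment of cardinality less than $\beth_\omega$. We say that $N$ is \emph{deep at $\Delta$} if there is an adequate type $p(\bar x,y)$ over $\Delta$, containing the $L(\Delta)$-theory of $N$, such that the set $\Phi$ of $\Delta$-formulas in $p$ satisfies
\[
\exists y\bigwedge\Phi\ <\ \bigwedge(\exists y\,\Phi)\quad\text{in }N.
\]
We say that $N$ is \emph{deep} if it is deep at every such $\Delta$.
\end{defin}

The non-strict inequality holds in every weak model.

\begin{lemma}\label{deep}
Assume that each $N_X$ is deep at every subfragment of $\Omega^X$. Then every limit $N^+$ of the $N_X$ is deep.
\end{lemma}
\begin{proof}
Let $N^+$ be a limit along $S$, and fix $\Delta$. For $X\in S$, let $q_X$ witness that $N_X$ is deep at $\Delta^X$. Let $p_X$ be the set of formulas $\sigma\in L(\Delta\cap X)$ with $\sigma^X\in q_X$. This is an adequate type over $\Delta\rest(\Delta\cap X)$. Take $p$ and $S'\subseteq S$ from Lemma \ref{limit}. By \eqref{los}, $p$ contains the $L(\Delta)$-theory of $N^+$.

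Let $\Phi$ be the set of $\Delta$-formulas in $p$. Choose $X\in S'$ containing the symbols $\bigwedge\Phi$ and $\bigwedge(\exists y\,\Phi)$. The set $\Psi=\{\varphi^X:\varphi\in\Phi\cap L(X)\}$ is exactly the set of $\Delta^X$-formulas in $q_X$. So the approximations of the two symbols are $\bigwedge\Psi$ and $\bigwedge(\exists y\,\Psi)$. By \eqref{los}, the strict inequality passes from $N_X$ to $N^+$.
\end{proof}

\begin{lemma}\label{start}
If $T$ has uncountably many countable models, then there is a deep weak model.
\end{lemma}
\begin{proof}
For each countable $X\subseteq\Omega$, Lemma \ref{closed} gives a countable model $M_X$ of $T$ that is not $\Omega^X$-closed. Let $\Delta$ be a subfragment of $\Omega^X$. Then $M_X$ is not $\Delta$-closed. So there are tuples $a,b$ and an element $c$ such that $\pp_\Delta(a)\subseteq\pp_\Delta(b)$, but no $d$ satisfies $\pp_\Delta(ac)\subseteq\pp_\Delta(bd)$. Otherwise the required endomorphisms could be built one element at a time.

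With $\Phi=\pp_\Delta(ac)$, the tuple $b$ satisfies $\bigwedge(\exists y\,\Phi)$ but not $\exists y\bigwedge\Phi$. So the type of $ac$ shows that the standard expansion of $M_X$ is deep at $\Delta$. Apply Lemma \ref{deep}.
\end{proof}

\subsection{New simple pairs}
The following lemma is the heart of the proof.

\begin{lemma}\label{step}
Let $N$ be a deep weak model, and let $\kappa<\beth_\omega$ be infinite. There is a deep weak model $N^+$ with the following properties.
\begin{enumerate}
\item $N$ and $N^+$ satisfy the same sentences of $L(\Omega_\kappa)$.
\item A pair of size at most $\kappa$ that is simple in $N$ is simple in $N^+$. Two pairs of size at most $\kappa$ that are not isomorphic in $N$ are not isomorphic in $N^+$.
\item If a pair of size at most $\kappa$ has a chain of subobjects of length $m<\omega$ in $N^+$, then it has one given by formulas of size at most $\kappa$.
\item Some simple pair of $N^+$ is not isomorphic to any pair of size at most $\kappa$.
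\end{enumerate}
\end{lemma}
\begin{proof}
Take $N_X=N$ for all $X\in[\Omega]^{\le\kappa}$, and let $N^+$ be a limit along $S$. It is deep by Lemma \ref{deep}.

Since $S$ is stationary, any $\kappa$ symbols lie in some $X\in S$. So, given finitely many formulas, we can choose $X\in S$ that contains their symbols and satisfies $\varphi^X=\varphi$ for those of size at most $\kappa$. We call such an $X$ \emph{large enough}.

Assertion (1) follows from \eqref{los} with $X$ large enough. Since $\sigma^X\in L(\Omega_\kappa)$, we conclude that
\begin{equation}\label{cond}
N^+\models\sigma\iff N\models\sigma^X\iff N^+\models\sigma^X\qquad(X\in S,\ \sigma\in L(X)).
\end{equation}
A proper non-zero subobject, an isomorphism, or a finite chain of subobjects is described by a single sentence. Approximating that sentence for a large enough $X$ proves (2) and (3).

We prove (4), working in $N^+$. Let $p$ and $\Phi$ witness that $N^+$ is deep at $\Omega_\kappa$. Put
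\[
\psi=\exists y\bigwedge\Phi,\qquad\varphi=\bigwedge(\exists y\,\Phi).
\]
Then $\psi<\varphi$. We claim that
\begin{equation}\label{shift}
\varphi\le\psi^X\qquad\text{for all }X\in[\Omega]^{\le\kappa}.
\end{equation}
Let $\chi\in\Phi\cap L(X)$. Then $\chi^X$ is an $\Omega_\kappa$-formula, and $\chi\le\chi^X$ by \eqref{mono}. So $\chi^X\in p$. Thus $p$ contains every conjunct of $(\bigwedge\Phi)^X$, which is a symbol of $\Omega_\kappa$. Since $p$ is adequate, the formula $(\bigwedge\Phi)^X(\bar x,y)$ belongs to $p$, and hence to $\Phi$. Therefore $\psi^X=\exists y\,(\bigwedge\Phi)^X$ is one of the conjuncts of $\varphi$. This proves \eqref{shift}.

By Lemma \ref{simple}, there is a simple pair $G=\varphi'/\psi'$ with $\psi\le\psi'<\varphi'\le\varphi$. Suppose that an $\Omega$-formula $\rho(u,v)$ defines an isomorphism from $G$ onto a pair $\varphi''/\psi''$ of size at most $\kappa$. Choose $X$ large enough for all these formulas. By \eqref{cond}, $\rho^X$ defines an isomorphism
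\[
(\varphi')^X/(\psi')^X\longrightarrow\varphi''/\psi'',
\]
and $\psi^X\le(\psi')^X$. Together with \eqref{shift}, this gives $\varphi'\le(\psi')^X$.

Choose $a\in\varphi'\setminus\psi'$ and $b\in\varphi''$ with $\rho(a,b)$. Then $b\notin\psi''$, because $\rho$ defines an injective map. On the other hand, $\rho^X(a,b)$ holds by \eqref{mono}, and $a\in(\psi')^X$. Since $\rho^X$ defines a homomorphism, $b\in\psi''$. This contradiction proves (4).
\end{proof}

\begin{theorem}\label{main}
If $T$ is scattered, then $T$ has only countably many countable models up to isomorphism.
\end{theorem}
\begin{proof}
Suppose not. Let $N_0$ be a deep weak model, given by Lemma \ref{start}, and let $\kappa_0=\aleph_0$. Given $N_j$ and $\kappa_j$, let $N_{j+1}$ be given by Lemma \ref{step}, and let $G_j$ be a simple pair of $N_{j+1}$ as in \ref{step}(4). Choose $\kappa_{j+1}<\beth_\omega$ at least as large as $\kappa_j$ and as the size of $G_j$.

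By \ref{step}(2), the following holds in $N_i$ whenever $i>j$. The pair $G_j$ is simple, and it is isomorphic neither to a pair of countable size nor to $G_l$ for any $l<j$.

Apply \ref{step}(3) to $N_1$. Each $\Delta_T$-pair $B$ satisfies one of the following there.
\begin{enumerate}
\item[(i)] $B$ has a composition series given by formulas of countable size.
\item[(ii)] $B$ has arbitrarily long finite chains of subobjects given by formulas of countable size.
\end{enumerate}
By \ref{step}(1) and (2), the same series or chains work in every $N_i$ with $i\ge1$.

By \ref{step}(1), the theories of the structures $N_j\rest L(\Omega_{\kappa_j})$ form an increasing chain. Let $N$ be a model of their union. Any finitely many formulas in its language lie in $L(\Omega_{\kappa_i})$ for all large $i$, and $N$ agrees with $N_i$ on that language. It follows that $N$ is a weak model for $\bigcup_j\Omega_{\kappa_j}$. It also follows that in $N$ the $G_j$ are simple, pairwise non-isomorphic and not isomorphic to pairs of countable size, and that each $\Delta_T$-pair satisfies (i) or (ii).

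Choose a countable set $X$ of symbols such that $N\rest L(X)$ is a weak model for $\Omega\rest X$. We may require $X$ to contain the symbols of all the $G_j$, and those of the series and chains in (i) and (ii) for the countably many $\Delta_T$-pairs.

In $N\rest L(X)$, the $G_j$ are still simple and pairwise non-isomorphic. A $\Delta_T$-pair of finite length in this structure falls under (i). By the Jordan--H\"older theorem, each of its composition factors is isomorphic to a factor of the series in (i), and so is not isomorphic to any $G_j$. This contradicts Lemma \ref{dim}.
\end{proof}

The Main Theorem follows from Fact \ref{morley} and Theorem \ref{main}.

\begin{cor}
Assume $R$ is a countable ring and $T_0$ is a first-order theory of $R$-modules, not necessarily complete. Each of the following classes has at most $\aleph_0$ or exactly $2^{\aleph_0}$ countable members up to isomorphism.
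\begin{enumerate}
\item The models of $T_0$.
\item The absolutely pure models of $T_0$.
\end{enumerate}
\end{cor}
\begin{proof}
Only (2) needs comment. A module is absolutely pure exactly when, for each finite matrix $A$ over $R$, it satisfies
\[
\forall\bar x\,\Big(\bigwedge_{\bar rA=0}\bar r\bar x=0\ \to\ \exists\bar y\,(A\bar y=\bar x)\Big).
\]
These are countably many implications between countable pp-formulas, so the Main Theorem applies.
\end{proof}

\section{Future work}

Flatness is axiomatized by countable \emph{disjunctions} of pp-formulas, which the Main Theorem does not allow. Lemma \ref{goldie} uses the generic types of a pair, and such axioms can exclude those types.

\begin{question}
Does the Main Theorem remain true if $T$ may also contain axioms $\forall\bar x(\varphi\to\bigvee_n\psi_n)$, with $\varphi$ and the $\psi_n$ pp-formulas? In particular, does it hold for the flat models of a first-order theory?
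\end{question}

Our proof is by contradiction and does not describe the theories with few countable models. The results of \cite{maz} suggest looking for an algebraic description.

\begin{question}
Which complete theories of modules have at most $\aleph_0$ countable models? Is there a countable ordinal that bounds the Scott ranks of the countable models of all such theories?
\end{question}

\end{document}
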